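\documentclass[UKenglish,cleveref,autoref,thm-restate]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\usepackage{amsmath,amssymb,algorithm,algorithmic}
\newcommand{\bM}{\mathbb{M}}
\DeclareMathOperator{\Ans}{Ans}
\DeclareMathOperator{\DD}{DD}

\title{Searching a Staircase Matrix in Linear and Universally Optimal Time}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc[500]{Theory of computation~Design and analysis of algorithms}
\keywords{Matrix searching, dynamic programming, universal optimality}

\begin{document}
\maketitle

\begin{abstract}
The row minima of a totally monotone matrix can be found in linear time. In many applications, however, only the entries below a staircase are defined. For $n\times n$ staircase matrices, Klawe and Kleitman [SIDMA'90] give an $O(n\,\alpha(n))$-time algorithm, where $\alpha$ is the inverse Ackermann function. Chan [SODA'21] removes the factor $\alpha(n)$ using randomisation and the stronger Monge property. It has remained open whether linear time suffices in general.

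We give a deterministic algorithm that finds the row minima of every $m\times n$ totally monotone staircase matrix in $O(m+n)$ time. The algorithm is online. It therefore solves one-dimensional dynamic programming with concave gap costs in linear time, and aligns two sequences under such costs in quadratic time.

Our analysis resembles the counting method that van der Hoog, Rotenberg and Rutschmann [2025] use for planar convex hulls. We fix the staircase, bound the running time by counting downdrafts, and inject the downdrafts into the possible outputs. This shows that the algorithm is optimal for every individual staircase.
\end{abstract}

\section{Introduction}

Matrix searching is a standard tool in computational geometry and dynamic programming. In a totally monotone matrix, any two columns change their relative order at most once, and always in the same direction. Aggarwal, Klawe, Moran, Shor and Wilber~\cite{smawk} find all row minima of such a matrix with $m$ rows and $n$ columns in $O(m+n)$ time.

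Many applications produce only part of a matrix. A basic example is the recurrence
\[
 E[r]=\min_{1\le j\le r}\bigl(D[j]+g(r-j+1)\bigr),
\]
where $D[j]$ is computed from $E[j-1]$. Here column $j$ starts in row $j$, so the defined entries lie below a \emph{staircase}. If $g$ is convex, then newer columns overtake older ones, and linear time is known~\cite{larsch}. If $g$ is concave, then older columns overtake newer ones. For this orientation the deterministic bound has stood at $O(n\,\alpha(n))$ since 1990~\cite{kk}. There was reason to suspect that this bound is tight, since Klawe~\cite{klawe} proves an $\Omega(n\,\alpha(n))$ lower bound for somewhat more general shapes.

We study the problem one staircase at a time. Let $\bM_S$ be the set of totally monotone matrices with staircase $S$, and let $\rho(A,M)$ be the running time of an algorithm $A$ on $M$. The open question concerns
\[
 \textnormal{worst-case}(A,m,n):=\max_{S\textnormal{ of size }m\times n}\ \max_{M\in\bM_S}\rho(A,M).
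\]
Following~\cite{abc,dijkstra,hrr}, we drop the outer maximum and consider
\[
 \textnormal{universal}(A,S):=\max_{M\in\bM_S}\rho(A,M).
\]

Van der Hoog, Rotenberg and Rutschmann~\cite{hrr} determine the corresponding quantity for planar convex hulls in three steps. They obtain a lower bound by counting outputs. They express the running time of an algorithm through the number of certain maps, which they call \emph{downdrafts}. They then relate the two counts by an injection that may spend a few extra bits per element.

\subparagraph{Contribution.}
Our analysis of staircase matrices has three similar steps, and borrows the term downdraft. Let $V(S)$ be the number of possible outputs for $S$. We give a deterministic online algorithm with running time $O(n+\log V(S))$, which is optimal for every $S$. As $V(S)\le\binom{m+n}{n}$, the running time is $O(m+n)$. This settles the complexity of staircase matrix searching. To our knowledge, a linear bound was not known even for randomised offline algorithms, unless the matrix is Monge.

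In~\cite{hrr}, downdrafts bound the number of inputs that share one witness list. Our outputs are unique, so we need no witnesses, and our downdrafts bound the number of outputs directly. The main new ingredient is an algorithm whose work can be charged to this count. Section~\ref{sec:consequences} gives consequences for dynamic programming, complete matrices and skyline matrices.

\section{Preliminaries}

Logarithms are binary. For integers $x<y$ we write $(x,y]=\{x+1,\dots,y\}$. We assume $n\ge2$.

\begin{definition}
A \emph{staircase} $S$ with $m$ rows and $n$ columns is a sequence $1=s_1\le s_2\le\dots\le s_n\le m$ of \emph{start rows}. In a matrix $M$ with staircase $S$, the entry $M[r,j]$ is defined if and only if $s_j\le r\le m$.
\end{definition}

For columns $a<b$, we call $a$ \emph{older} and $b$ \emph{newer}. In a row $r$ where both are defined, $a$ \emph{beats} $b$ if $M[r,a]\le M[r,b]$, and otherwise $b$ beats $a$. The column that beats all other defined columns \emph{wins} the row. The particular tie rule does not matter to our algorithm: it only needs each row to order its columns linearly.

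\begin{definition}\label{def:monotone}
The matrix $M$ is \emph{totally monotone} if, whenever a column beats a newer column in some row, it also does so in all later rows.
\end{definition}

Of the four corners that a staircase can occupy, two lead to this form after reflections. The other two lead to the orientation for which linear time is known. The following is immediate from the definition.

\begin{observation}\label{obs:monotone}
Consider a set of columns that are all defined from row $r$ onwards. The index of the best column of this set is non-increasing along the rows $r,\dots,m$. If one of these columns beats an older one in row $y\ge r$, then it does so in all rows $r,\dots,y$.
\end{observation}

\subparagraph{The staircase problem.}
The input is a staircase $S$ and constant-time access to the entries of a matrix $M\in\bM_S$. The \emph{answer} of $M$ maps each row to its winner. It is reported as a list of runs of consecutive rows with a common winner. We denote by $\Ans(S)$ the set of answers of all matrices in $\bM_S$, and put $V(S)=|\Ans(S)|$.

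\subparagraph{Algorithms.}
Let $\mathcal A$ be the set of deterministic algorithms that always report the answer and learn about $M$ only by comparing two entries. Arithmetic on row and column indices takes constant time. An algorithm is \emph{online} if, for every $j$, it reports the winners of all rows before $s_j$ before it accesses column $j$.

\subparagraph{Universal optimality.}
We call $A\in\mathcal A$ \emph{universally optimal} if there is a constant $c$ with $\textnormal{universal}(A,S)\le c\cdot\textnormal{universal}(A',S)$ for all staircases $S$ and all $A'\in\mathcal A$. The competitor $A'$ may be tailored to $S$ and need not be online.

\subparagraph{Prior work.}
We use one earlier algorithm as a subroutine.

\begin{theorem}[SMAWK~\cite{smawk}]\label{thm:smawk}
Given $a$ rows and $b$ columns of a totally monotone matrix, both in sorted order, such that all $ab$ entries are defined, one can find the best of these columns in each of these rows in $O(a+b)$ time.
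\end{theorem}

For $n\times n$ staircase matrices, Aggarwal and Klawe~\cite{ak} obtain $O(n\log\log n)$ time. Klawe and Kleitman~\cite{kk} improve this to $O(n\,\alpha(n))$, also for the online dynamic programming problem. Larmore~\cite{larmore} gives an algorithm that is optimal, but whose running time was left undetermined. Chan~\cite{chan} achieves $O(n)$ expected time for Monge staircase matrices, which form a proper subclass.

Our algorithm borrows several known ideas. It keeps candidate columns on a stack, as do Miller and Myers~\cite{mm} and Galil and Giancarlo~\cite{gg}. Its search trees combine bisection with the doubling search of Bentley and Yao~\cite{by}. It walks through these trees with backtracking, as in the noisy binary search of Feige, Raghavan, Peleg and Upfal~\cite{frpu}. Sharing one binary search among many hidden integers is related to the work of Gao, Guibas, Kirkpatrick, Ramshaw and Saxe~\cite{ggkrs} on finding extrema by threshold tests. We prove:

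\begin{restatable}{theorem}{main}\label{thm:main}
There is a deterministic online algorithm that solves the staircase problem in $O(n+\log V(S))$ time. It is universally optimal, and its running time is $O(n\log(2+m/n))\subseteq O(m+n)$.
\end{restatable}

\section{Deriving a universal lower bound}\label{sec:lower}

Fix a staircase $S$. An algorithm has to tell all answers in $\Ans(S)$ apart, which gives the following bound.

\begin{theorem}\label{thm:lower}
For every $A\in\mathcal A$, we have $\textnormal{universal}(A,S)\in\Omega(n+\log V(S))$.
\end{theorem}
\begin{proof}
On inputs from $\bM_S$, the algorithm is a decision tree with at most three children per node and at least $V(S)$ leaves. Its height is $\Omega(\log V(S))$. Moreover, every matrix with constant columns is totally monotone. For such a matrix, finding the winner of row $m$ amounts to finding the minimum of $n$ arbitrary numbers. This takes $n-1$ comparisons.
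\end{proof}

This lower bound never exceeds $O(m+n)$:

\begin{lemma}\label{lem:count}
$V(S)\le\binom{m+n}{n}$.
\end{lemma}
\begin{proof}
Fix $M\in\bM_S$, and let $W$ be the set of columns that win some row. For $j\in W$, let $\ell_j$ be the last row that $j$ wins. The set $L=\{\ell_j\mid j\in W\}$ has $|W|$ elements.

The winner $a$ of row $r$ is the newest $j\in W$ with $s_j\le r\le\ell_j$. Indeed, $a$ satisfies these conditions. If a newer column $b$ did too, then $a$ would beat $b$ in row $r$, and hence in row $\ell_b$, a contradiction.

The winners of the rows before $r$, together with $L$, tell us which columns have $\ell_j<r$. By induction on $r$, the pair $(W,L)$ thus determines the answer. There are $\sum_k\binom nk\binom mk=\binom{m+n}{n}$ such pairs.
\end{proof}

\section{Designing and analysing a lazy sweep}\label{sec:upper}

We first present the algorithm. We then charge its work to nodes of search trees, and bound the number of these nodes by counting downdrafts.

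\subparagraph{High-level overview.}
We sweep over the rows and insert each column at its start row. The remaining rows are divided into blocks, each with a list of candidate columns. Inside a block, we do not know where one candidate overtakes the next. A separate binary search for each such row would be too slow. When the sweep reaches a block, we instead run a single search, in which every pair of neighbouring candidates makes one step. If this search explores many new nodes, then it divides the block finely. If it often retraces its steps, then many candidates can be deleted.

\subparagraph{Search trees.}
The search takes place in the following tree. It moves away from both ends of an interval in doubling steps, and bisects the parts that it passes.

\begin{definition}\label{def:tree}
For an interval $(p,q]$ and $j\ge0$, let $U_j=\{p+2^j,\dots,q+1-2^j\}$. Let $J$ be the least $j$ with $|U_j|\le2^{j+1}$. The \emph{search tree} of $(p,q]$ has root $U_0=(p,q]$.
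\begin{itemize}
\item For $j<J$, the node $U_j$ has three children: its first $2^j$ rows, $U_{j+1}$, and its last $2^j$ rows.
\item Every other node with $\ell\ge2$ rows has two children: its first $\lceil\ell/2\rceil$ rows, and the rest.
\end{itemize}
The nodes $U_0,\dots,U_J$ form the \emph{trunk}, and $U_j$ has \emph{scale} $j$. A node outside the trunk with $\ell$ rows has scale $\lceil\log\ell\rceil$.
\end{definition}

The leaves are single rows. We store a node by its endpoints and, for a trunk node $U_j$, the number $2^j$. Its children can then be generated in constant time.

\begin{lemma}\label{lem:tree}
Every node of scale $j$ is contained in $U_j$. Any $2^j$ consecutive rows meet at most four nodes of scale $j$.
\end{lemma}
\begin{proof}
A non-trunk node of scale $j$ lies in a non-trunk child of some $U_i$. That child has at most $2^i$ rows, so $j\le i$ and $U_i\subseteq U_j$. Outside the trunk, the scale strictly decreases from parent to child. Hence the non-trunk nodes of scale $j$ are disjoint. Each has more than $2^{j-1}$ rows, so at most three of them meet $2^j$ consecutive rows. The trunk contributes at most one more node.
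\end{proof}

\subparagraph{Blocks and links.}
In the description of the algorithm, winners are taken among the columns inserted so far. These columns are all defined from the current row $r$ onwards.

\begin{definition}\label{def:block}
A \emph{block} is an interval $(x,y]$ with a doubly linked list of inserted columns, sorted from newest to oldest. The list contains the winners of all rows $x,\dots,y$. Its first column wins row $x$, and its last column wins row $y$. A \emph{link} is a pair of neighbours in the list. A block without links is \emph{plain}.
\end{definition}

We maintain rows $r=x_0<x_1<\dots<x_t=m$, which we call \emph{posts}. We store the winner of every post and a block for every $(x_i,x_{i+1}]$.

A plain block belongs to no search tree. When it receives a link, we \emph{plant} a new search tree with this block as the root. A block with a link is always a node of a planted tree, and it remains that node until it is split or removed. Nodes of different trees count as different nodes.

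\subparagraph{Inserting a column.}
To insert a column $j$ with $s_j=r$, compare it with the winners of $x_0,x_1,\dots$, each in its own row, until $j$ loses or the posts run out. If $j$ loses at $x_0$, discard it. Otherwise let $x_i$ be the last post that it wins, and proceed as follows.
\begin{itemize}
\item Record $j$ as the winner of $x_0$ and $x_i$. If $i>0$, replace all blocks and posts between them by one plain block with list $(j)$.
\item If $i<t$, put $j$ at the front of the list of $(x_i,x_{i+1}]$. If that block was plain, plant a tree.
\end{itemize}
By Observation~\ref{obs:monotone}, the rows won by $j$ form a prefix of $r,\dots,m$. So all blocks again satisfy Definition~\ref{def:block}. An insertion adds at most one link.

\subparagraph{Cleaning a block.}
To \emph{clean} a block $(x,y]$, apply the following rules to its links $a<b$ as long as possible. If $a$ beats $b$ in row $x$, delete $b$. If $b$ beats $a$ in row $y$, delete $a$. If $y=x+1$, also delete all columns except the first and the last.

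A deleted column wins none of the rows $x,\dots,y$. In particular, the first and last columns stay. We scan the list and step back once after each deletion, so cleaning takes time linear in the length of the list.

The \emph{crossing} of a link $a<b$ in a cleaned block is the first row in which $a$ beats $b$. It lies in $(x,y]$. We never compute crossings. We only test whether a crossing is at most some row $z\in\{x,\dots,y\}$, by comparing $a$ and $b$ in row $z$.

\begin{algorithm}[h]
\caption{Split(block $\beta$ with at least one link and at least two rows)}\label{alg:split}
\begin{algorithmic}[1]
\STATE Clean $\beta$. Let $c_1,\dots,c_k$ denote the crossings of its links, in list order.
\STATE $u\gets$ the tree node $\beta$
\FOR{$i=1,\dots,k$}
 \IF{$c_i\notin u$}
  \STATE $u\gets$ the parent of $u$ \hfill\emph{up step}
 \ELSIF{$u$ is not a leaf}
  \STATE Mark $u$ as \emph{opened}; $u\gets$ the child of $u$ that contains $c_i$ \hfill\emph{down step}
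 \ELSE
  \STATE Stay at $u$ \hfill\emph{idle step}
 \ENDIF
\ENDFOR
\STATE The unopened children of the opened nodes partition $\beta$. Call them \emph{pieces}.
\STATE With one call to SMAWK on the list of $\beta$, find the winners of $x$ and $y$ for all pieces $(x,y]$.
\STATE Give each piece the sublist between these two winners, both included.
\STATE Replace $\beta$ by the pieces, and clean each piece.
\end{algorithmic}
\end{algorithm}

\subparagraph{Splitting a block.}
Algorithm~\ref{alg:split} performs the shared search. All crossings lie in $\beta$, so the walk never leaves the subtree of $\beta$, and its first step opens $\beta$. The pieces are valid blocks by Observation~\ref{obs:monotone}. Those with a link stay in the tree of $\beta$.

Consecutive sublists share exactly one column. So, before the last cleaning, the $k$ links are distributed over the pieces in order, and no link is created. We store the opened nodes and their children explicitly. This provides parent pointers and lists the at most $2k+1$ pieces in order. After the first cleaning, a split therefore takes $O(k)$ time by Theorem~\ref{thm:smawk}.

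\begin{algorithm}[h]
\caption{Sweep(staircase $S$, matrix $M$)}\label{alg:sweep}
\begin{algorithmic}[1]
\STATE $r\gets1$. Make rows $1$ and $m$ posts won by column $1$, with a plain block between them if $m>1$.
\LOOP
 \STATE Insert all columns $j\ge2$ with $s_j=r$, from oldest to newest.
 \STATE If $r=m$, report its winner and stop.
 \WHILE{the first block has a link and at least two rows}
  \STATE Split the first block.
 \ENDWHILE
 \STATE Let $(r,y]$ be the first block. Let $r'$ be the minimum of $y$ and all start rows after $r$.
 \STATE Report the winner of post $r$ for the rows $r,\dots,r'-1$.
 \STATE If $r'=y$, remove the first block. Otherwise it is plain; shorten it to $(r',y]$.
 \STATE $r\gets r'$
\ENDLOOP
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:sweep} is the complete procedure. When it reports a run, the first block is plain or $r'=r+1$. No further column starts before $r'$. So the reports are correct, and the algorithm is online. Consecutive runs with the same winner are merged.

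\subsection{Runtime analysis}

The first lemma says that every split either opens many nodes or deletes many columns.

\begin{lemma}\label{lem:walk}
Suppose that a split has $k$ links after its first cleaning, opens $f$ nodes, and deletes $d$ columns when it cleans the pieces. Then $k\le9f+10d$.
\end{lemma}
\begin{proof}
Call one of the $k$ links \emph{kept} if it is still a link of a piece at the end of the split, and \emph{lost} otherwise. We use the same words for the step that the link makes. A deletion destroys two links, so the number $\lambda$ of lost links is at most $2d$.

The crossing of a kept link lies in its piece, and the links are distributed over the pieces in order. Every child $v$ of an opened node is a union of consecutive pieces. Hence:
\begin{equation}\label{eq:convex}
 \text{if links } h<i<l \text{ are kept and } c_h,c_l\in v, \text{ then } c_i\in v.
\end{equation}

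Consider the steps along the edge between $v$ and its parent. They alternate between down and up, starting with down. The crossing of a down step lies in $v$, and that of an up step does not. By~\eqref{eq:convex}, each consecutive down--up--down triple on this edge contains a lost step. A step belongs to at most two such triples. So if $\lambda_v$ steps on this edge are lost, then at most $1+2\lambda_v$ steps on it go down.

There are at most $3f$ choices of $v$. Thus there are at most $3f+2\lambda$ down steps, and at most as many up steps.

An idle step takes place at a piece that consists of one row and contains the crossing. If the step is kept, then its link belongs to this piece. After cleaning, such a piece has at most one link. So there are at most $3f+\lambda$ idle steps. In total, $k\le9f+5\lambda\le9f+10d$.
\end{proof}

We cannot afford to charge every opened node to its rows, because insertions may erase blocks and the same rows may then be divided again. We only charge nodes of the following kind.

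\begin{definition}
A node of a planted tree is \emph{busy} if Split is at some time called on it or on one of its descendants in that tree. Let $B$ be the total number of busy nodes.
\end{definition}

\begin{lemma}\label{lem:time}
Algorithm~\ref{alg:sweep} takes $O(n+B)$ time.
\end{lemma}
\begin{proof}
Let $K$ and $F$ be the sums of $k$ and $f$ over all splits. Let $D$ be the number of deletions in all cleanings. Let $R$ be the total number of links that blocks have when they are removed without being split. Only insertions increase the number of links, by at most one each, and each deletion decreases it by one. Hence $D+R\le n-1$.

All splits together take $O(K+D)$ time, and $O(n+K)$ blocks are ever created. An insertion takes constant time, plus constant time per removed block. Every iteration of the sweep except the last removes a block or moves to a start row. So the running time is $O(n+K)$. By Lemma~\ref{lem:walk}, $K\le9F+10D$.

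It remains to bound $F$. Later walks in a tree start at unopened nodes, so each node is opened in at most one split. Assign to each opened node $u$ the link whose step first opened it. Within one split, different nodes receive different links. There are three cases.
\begin{itemize}
\item The link is lost. This happens at most $2D$ times in total.
\item The link is kept, and its piece is never split. Such a piece keeps all its links until it is removed. This happens at most $R$ times in total.
\item The link is kept, and its piece is later split. Both $u$ and the piece contain the crossing, so the piece is a descendant of $u$. Then $u$ is busy.
\end{itemize}
Therefore $F\le2D+R+B$.
\end{proof}

\subsection{Bounding the running time by downdrafts}

\begin{definition}
A \emph{downdraft} of $S$ is a sequence of rows $y_1<\dots<y_k\le m$, with $0\le k\le n-1$, such that $y_i>s_{i+1}$ for all $i$. We denote the set of all downdrafts of $S$ by $\DD(S)$.
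\end{definition}

Thus a downdraft sends the columns $2,\dots,k+1$, in order, to rows strictly below their starts.

\begin{theorem}\label{thm:upper}
For every $M\in\bM_S$, Algorithm~\ref{alg:sweep} takes $O(n+\log|\DD(S)|)$ time.
\end{theorem}

\subparagraph{The proof.}
Call a split \emph{final} if none of the pieces that it creates with a link is ever split. Successive splits at the same current row act on nested blocks of one tree, so only the last of them can be final. Let $z_1<\dots<z_w$ be the current rows at which final splits take place, and put $g_i=z_{i+1}-z_i$.

The block of the $i$th final split has the form $(z_i,y]$. We call $z_i+1$ a \emph{mark} of the tree of this block. Every busy node is, or is an ancestor of, a block whose split is final. So every busy node contains a mark of its own tree. In particular, $B=0$ if $w=0$, and we assume from now on that $w\ge1$.

\begin{lemma}\label{lem:supply}
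We have $w\le n-1$, and $s_{i+1}\le z_i$ for all $i\le w$.
\end{lemma}
\begin{proof}
The first and last columns of a block with a link are different. So every split creates a piece with a link. If the split is final, then this piece keeps its links until it is removed. Just after the $i$th final split, at least $i$ links are therefore present or have been removed together with their blocks. Each insertion adds at most one link, so the columns $2,\dots,i+1$ have been inserted by then.
\end{proof}

The next lemma shows that different trees cannot charge the same rows at the same scale. This is the reason for the doubling steps in Definition~\ref{def:tree}.

\begin{lemma}\label{lem:separate}
Let $\mu$ and $\mu'$ be marks of different trees. If each lies in a node of scale $j$ of its own tree, then $|\mu-\mu'|\ge2^j$.
\end{lemma}
\begin{proof}
Let $T$ and $T'$ be the trees of $\mu$ and $\mu'$. By symmetry, assume that $T'$ is planted later, on the plain block $(p,q]$, while the current row is $r\le p$. Let $\beta$ be the block of $T$ whose final split gives the mark $\mu$. We claim that $\mu\notin(p,q]$.

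Suppose that $\beta$ is split before $T'$ is planted. At each current row, all insertions precede all splits. So $\beta$ is split at a current row before $r$, and $\mu\le r\le p$.

Otherwise, consider the moment just before $T'$ is planted. Then $\beta$ is contained in a current block of $T$, which has a link. This block is different from the plain block $(p,q]$, and hence disjoint from it. This proves the claim.

By Lemma~\ref{lem:tree}, $p+2^j\le\mu'\le q+1-2^j$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:busy}
If every planted tree has at most $H$ rows in its root, then
\[
 B\le4\Bigl(1+\log H+\sum_{i=1}^{w-1}(3+\log g_i)\Bigr).
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:tree}, only scales $j$ with $2^j\le H$ occur. Fix such a scale. Cover the marks greedily by \emph{windows} of $2^j$ consecutive rows, each starting at the first uncovered mark. The gaps $g_i$ between the starts of two consecutive windows add up to at least $2^j$. So the number of windows is at most
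\[
 1+\sum_{i=1}^{w-1}\min\{1,g_i/2^j\}.
\]
For each busy node of scale $j$, choose a mark of its tree inside the node, and assign the node to the window of that mark. By Lemma~\ref{lem:separate}, all nodes assigned to one window belong to one tree. By Lemma~\ref{lem:tree}, there are at most four of them. We now sum over the scales, using $\sum_{j\ge0}\min\{1,g/2^j\}\le3+\log g$ for $g\ge1$.
\end{proof}

We can now count downdrafts. Choose any $y_i\in(z_i,z_{i+1}]$ for each $i<w$. These rows are increasing, and $y_i>z_i\ge s_{i+1}$ by Lemma~\ref{lem:supply}. Every choice is thus a downdraft, and
\[
 \prod_{i=1}^{w-1}g_i\le|\DD(S)|.
\]
All trees are planted inside $(s_2,m]$, so we may take $H=m-s_2$. Every single row of this interval is a downdraft, so $H\le|\DD(S)|$ as well. Lemma~\ref{lem:busy} gives $B\le12n+8\log|\DD(S)|$. Together with Lemma~\ref{lem:time}, this proves Theorem~\ref{thm:upper}.

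\section{Proving universal optimality}\label{sec:final}

Theorem~\ref{thm:lower} counts answers, and Theorem~\ref{thm:upper} counts downdrafts. We connect the two by constructing, for each downdraft, a matrix whose answer nearly determines it.

\begin{lemma}\label{lem:injection}
There is an injective map $\Phi:\DD(S)\hookrightarrow\Ans(S)\times\{0,1\}^n$.
\end{lemma}
\begin{proof}
Fix a downdraft $y_1<\dots<y_k$, and let $Y$ be its set of rows. For $i=1,\dots,k$, let $j_i$ be the newest column outside $\{1,j_1,\dots,j_{i-1}\}$ that starts before row $y_i$. It exists, since the $i$ columns $2,\dots,i+1$ all start before $y_i$. Give $j_i$ the \emph{deadline} $e_{j_i}=y_i$, and give all other columns $j\ge2$ the deadline $e_j=m+1$. For $r\ge s_j$, define
\[
 M[r,j]=\begin{cases}
 0&\text{if }j=1,\\
 -j&\text{if }j\ge2\text{ and }r<e_j,\\
 j&\text{if }j\ge2\text{ and }r\ge e_j.
 \end{cases}
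\]
For $a<b$, column $a$ beats column $b$ in row $r\ge s_b$ exactly if $r\ge e_b$. So $M\in\bM_S$. The winner of row $r$ is the newest $j\ge2$ with $s_j\le r<e_j$, or column $1$ if there is none.

We let $\Phi$ consist of the answer of $M$ and, for each column $j$, one bit that records whether $s_j\in Y$. We show that this determines $Y$.

The columns with deadline at most $y_i-1$ are exactly $j_1,\dots,j_{i-1}$. So $j_i$ wins row $y_i-1$, and it does not win row $y_i$. Conversely, the winner can only change at a start row or at a deadline. Hence a row that is not a start row lies in $Y$ if and only if its winner differs from that of the previous row. The bits decide membership for the start rows.
\end{proof}

\begin{corollary}\label{cor:count}
For every staircase $S$, we have $|\DD(S)|\le2^n\cdot V(S)$.
\end{corollary}

\main*
\begin{proof}
By Theorem~\ref{thm:upper} and Corollary~\ref{cor:count}, Algorithm~\ref{alg:sweep} takes $O(n+\log V(S))$ time. This matches Theorem~\ref{thm:lower}. By Lemma~\ref{lem:count},
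\[
 \log V(S)\le\log\binom{m+n}{n}\le n\log\frac{e(m+n)}{n}\in O\bigl(n\log(2+m/n)\bigr).\qedhere
\]
\end{proof}

\section{Applying the algorithm}\label{sec:consequences}

\subparagraph{Dynamic programming.}
The next corollary removes the factor $\alpha(n)$ from the dynamic programming bound of~\cite{kk}.

\begin{corollary}
Let $\omega$ be computable in constant time and satisfy
\[
 \omega(a,r')-\omega(b,r')\le\omega(a,r)-\omega(b,r)\qquad\text{for all }a<b\le r<r'.
\]
Let $D[1]$ be given, and let $D[j]$ be computable from $E[j-1]$ in constant time. Then the values $E[r]=\min_{j\le r}(D[j]+\omega(j,r))$ for $r=1,\dots,n$ can be computed in $O(n)$ time.
\end{corollary}
\begin{proof}
The matrix $M[r,j]=D[j]+\omega(j,r)$ with $s_j=j$ is totally monotone. Since the algorithm is online, $D[j]$ is available when column $j$ is first accessed.
\end{proof}

The condition holds for $\omega(j,r)=g(r-j+1)$ whenever $g$ is concave. Aligning two sequences with gap cost $g$ and substitution cost $\sigma$ amounts to evaluating~\cite{gg,mm}
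\[
 C[i,k]=\min\Bigl\{C[i-1,k-1]+\sigma(i,k),\ \min_{i'<i}\bigl(C[i',k]+g(i-i')\bigr),\ \min_{k'<k}\bigl(C[i,k']+g(k-k')\bigr)\Bigr\}.
\]
As in those works, we fill the table row by row and run one online instance for each of its rows and columns. For concave $g$, sequences of lengths $m$ and $n$ can thus be aligned in $O(mn)$ time.

\subparagraph{Complete matrices.}
When all entries are defined, the algorithm is also output-sensitive.

\begin{corollary}
If $s_n=1$ and exactly $h$ columns win a row, then Algorithm~\ref{alg:sweep} takes $O(n+h\log(2m/h))$ time.
\end{corollary}
\begin{proof}
All insertions precede all splits. For each final split, choose a piece with a link. These pieces are disjoint, and the answer changes in each of them. By Observation~\ref{obs:monotone}, it changes $h-1$ times in total, so $w<h$. Concavity of the logarithm gives $\sum_i\log g_i\le h\log(1+m/h)$. Now apply Lemmas~\ref{lem:time} and~\ref{lem:busy} with $H=m$.
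\end{proof}

\subparagraph{Skyline matrices.}
In a \emph{skyline matrix}, the start rows need not be sorted. We assume that some column starts in row $1$. Total monotonicity is as in Definition~\ref{def:monotone}, where older and newer refer to the column indices. For $n\times n$ skyline matrices, Klawe~\cite{klawe} finds the row minima with $O(n\,\alpha(n))$ comparisons.

\begin{theorem}
The row minima of an $m\times n$ totally monotone skyline matrix can be found deterministically and online with $O(n\log(2+m/n))\subseteq O(m+n)$ comparisons of entries.
\end{theorem}
\begin{proof}
We begin with any column that starts in row $1$, and insert the others at their start rows. Only the insertion procedure changes.

Let $j$ be the inserted column. Call a post \emph{early} if its winner has a larger index than $j$, and \emph{late} otherwise. We apply Observation~\ref{obs:monotone} before and after adding $j$. It shows that early posts precede late posts, and that $j$ wins a suffix of the early posts and a prefix of the late posts. We find these by scanning in both directions from the boundary between early and late posts.

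If $j$ wins no post, then it can only win rows between the last early post and the first late post. We add it to the list of that block in sorted position, or discard it if there is no such block. Otherwise $j$ wins consecutive posts $x_a,\dots,x_b$. We replace the blocks between them, if any, by a plain block. We add $j$ to the block that ends at $x_a$, if there is one, and delete all older columns from that list. We add $j$ to the block that begins at $x_b$, if there is one, and delete all newer columns from that list. As before, we plant a tree whenever a plain block receives a link.

An insertion uses a constant number of comparisons, plus a constant number per removed block. It adds at most two links, and it never turns a block with a link into a plain block without removing it. Lemmas~\ref{lem:walk}, \ref{lem:separate} and~\ref{lem:busy} hold unchanged.

In the proof of Lemma~\ref{lem:time}, we now include the deletions made by insertions in $R$. Then $D+R\le2n$. A piece that is never split contributes at least its initial number of links to $R$. So the proof gives $O(n+B)$ comparisons, and $w\le R\le2n$. Hence $\sum_i\log g_i\le2n\log(1+m/(2n))$, and Lemma~\ref{lem:busy} with $H=m$ gives the bound.
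\end{proof}

This last theorem bounds comparisons only. It does not count the time needed to locate the index $j$ among the stored columns.

\end{document}
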